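\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Embedded Weingarten surfaces of finite topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a properly embedded, uniformly elliptic Weingarten surface $\kappa_2=f(\kappa_1)$ of minimal type, with finite topology and bounded curvature, has finite total curvature whenever $f'(0)\neq-1$, and that this fails for every $f$ with $f'(0)=-1$. If $f'(0)\neq -1$ and $f(t)/t$ also stays away from $-1$ at infinity, we obtain curvature estimates for embedded disks, and the curvature bound can be dropped. In both cases, planes and rotational catenoids are the only examples with at most two ends.
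\end{abstract}

\maketitle

\section{Introduction}

Consider an oriented surface $\Sigma\subset\R^3$ whose principal curvatures $\kappa_1\geq\kappa_2$ are related by
\begin{equation}\label{W}
\kappa_2=f(\kappa_1),
\end{equation}
where $f\in C^{1,1}_{loc}[0,+\infty)$ and, for some $0<\Lambda<1$,
\begin{equation}\label{UE}
f(0)=0,\qquad -1/\Lambda\leq f'\leq-\Lambda .
\end{equation}
Such a $\Sigma$ is a \emph{uniformly elliptic Weingarten surface of minimal type}. The choice $f(t)=-t$ gives the minimal surfaces. In general there is no variational structure and no conserved flux.

The ends of these surfaces are well understood once their total curvature is known to be finite. Barbieri, G\'alvez, Lian and Zhang \cite{BGLZ} found the asymptotic behavior of such embedded ends, which is governed by $f'(0)$, and Benedetti \cite{Ben} refined it. Espinar and Mesa \cite{EM} extended the theorems of Jorge--Meeks and Schoen. For the rotational examples, see \cite{FM,ST}.

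In minimal surface theory, finite total curvature need not be assumed. Collin \cite{Col} proved that a properly embedded minimal surface of finite topology with at least two ends has finite total curvature. With one end this is false. The structure theory of Colding and Minicozzi \cite{CM2,CM4} led Meeks and Rosenberg \cite{MR} to the uniqueness of the helicoid. These works rely on least area barriers and on the stability inequality, which are not available for \eqref{W}. The curvature estimates known for \eqref{W} require the Gauss image to lie in a hemisphere \cite{FGM}, or else a bound on the area \cite{SS}.

In this paper we determine the equations \eqref{W}--\eqref{UE} for which finite topology forces finite total curvature, among properly embedded surfaces of bounded curvature. They are exactly those with $f'(0)\neq-1$. For them the conclusion is stronger than for minimal surfaces, since it includes the case of one end. We remove the curvature bound under the additional condition
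\begin{equation}\label{infty}
\liminf_{t\to+\infty}\left|1+\frac{f(t)}{t}\right|>0 .
\end{equation}
Both conditions hold, for instance, for $\kappa_2=-a\kappa_1$ with $0<a\neq1$.

All surfaces are connected. We write $|\sigma|$ for the norm of the second fundamental form, $B_r(p)$ for Euclidean balls and $\cB_r(p)$ for intrinsic balls.

Section \ref{S2} contains preliminary material. In Section \ref{S3} we estimate from below the empty space above an almost flat piece of an embedded surface, and in Section \ref{S4} we turn this into a bound for the total curvature. Our main results for $f'(0)\neq-1$ are proved in Section \ref{S5}. The first is a curvature estimate for embedded disks, with no assumption on their area, boundary or Gauss map.

\begin{theorem}\label{T1}
Assume $f'(0)\neq-1$ and \eqref{infty}. Let $\Sigma$ satisfy \eqref{W}--\eqref{UE} and be properly embedded in $U$, where $U$ is an open ball or $\R^3$. Let $p\in\Sigma$. If $B_r(p)\subset U$ and $\cB_r(p)$ lies in a simply connected domain of $\Sigma$, then
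\[
|\sigma(p)|\leq C/r,
\]
where $C$ depends only on $f$.
\end{theorem}

The helicoid shows that no such estimate holds for minimal disks. The closest known result is that of Meeks and Tinaglia \cite{MT} for disks of nonzero constant mean curvature. Our central result is the following.

\begin{theorem}\label{T2}
Assume $f'(0)\neq-1$. Let $\Sigma$ satisfy \eqref{W}--\eqref{UE} and be properly embedded in $\R^3$, and let $E$ be an annular end of $\Sigma$. If \eqref{infty} holds, or if $|\sigma|$ is bounded on $E$, then $E$ has finite total curvature.
\end{theorem}

The description of ends in \cite{BGLZ} therefore applies under a topological hypothesis, and we obtain a classification.

\begin{corollary}\label{C1}
Assume $f'(0)\neq-1$. Let $\Sigma$ satisfy \eqref{W}--\eqref{UE}, be properly embedded in $\R^3$ and have finite topology. Suppose that \eqref{infty} holds or that $|\sigma|$ is bounded. Then:
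\begin{enumerate}
\item[(i)] $\Sigma$ has finite total curvature. Each end is a graph that either converges to a plane or grows like $|x|^{1-a}$, where $a=\min\{|f'(0)|,1/|f'(0)|\}$.
\item[(ii)] If $\Sigma$ has one end, it is a plane.
\item[(iii)] If $\Sigma$ has two ends, it is rotational.
\end{enumerate}
\end{corollary}

In Section \ref{S6} we show that the condition $f'(0)\neq-1$ is necessary in all these statements.

\begin{theorem}\label{T3}
If $f'(0)=-1$, then \eqref{W}--\eqref{UE} has a solution that is properly embedded in $\R^3$ and simply connected, with bounded curvature and infinite total curvature.
\end{theorem}

The idea behind Theorems \ref{T1} and \ref{T2} is that consecutive sheets of a properly embedded surface have opposite orientations, so they solve different equations. When $f'(0)\neq-1$, the distance between them is superharmonic, and its Laplacian controls the whole Hessian of the sheets. This bounds the total curvature by a volume, and it rules out long multivalued graphs. We then show that infinite total curvature would produce such a graph. That step adapts the search for sectors at a doubling scale in \cite{CM2}, with our volume bound in place of stability.

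We do not settle two cases: ends of unbounded curvature when \eqref{infty} fails, and the analogue of Collin's theorem when $f'(0)=-1$.

\section{Preliminaries}\label{S2}

Let $N$ be the unit normal, $S=-dN$ the shape operator and $K$ the Gaussian curvature. Put $H=(\kappa_1+\kappa_2)/2$ and $\tau=(\kappa_1-\kappa_2)/2$. The map $t\mapsto(t-f(t))/2$ is an increasing bijection of $[0,+\infty)$, so \eqref{W} can be written as
\begin{equation}\label{h}
H=h(\tau).
\end{equation}
Here $h(0)=0$ and $h$ is $k$-Lipschitz, with $k=(1-\Lambda)/(1+\Lambda)<1$. The condition $f'(0)\neq-1$ means $h'(0)\neq0$, and \eqref{infty} means $\liminf_{t\to\infty}|h(t)|/t>0$.

By a \emph{solution} we mean an oriented immersed $C^2$ surface that satisfies \eqref{h} for some $k$-Lipschitz $h$ with $h(0)=0$. This family of functions is compact under locally uniform convergence. Reversing the orientation replaces $h$ by $-h$, and dilating the surface by $\lambda$ replaces $h(t)$ by $h(\lambda t)/\lambda$.

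We shall use three basic facts.
\begin{itemize}
\item $H-h(\tau)$ is a nondecreasing function of $S$.
\item $K\leq0$ and $|\sigma|\leq C|\kappa_i|$ for $i=1,2$. In particular $|\sigma|^2\leq C|K|$.
\item The Gauss map is quasiregular, hence open or constant (see \cite{FGM}). So a solution that contains a planar open set is planar.
\end{itemize}

\begin{lemma}\label{holder}
There are $\alpha\in(0,1)$ and $C$, depending only on $\Lambda$, with the following property. If $\cB_s(p)$ is relatively compact in a solution and $|\sigma|\leq\mu\leq1/s$ on it, then
\[
|S(q)-S(q')|\leq C\mu\,\big(d(q,q')/s\big)^{\alpha}\qquad\text{for } q,q'\in\cB_{s/2}(p).
\]
\end{lemma}

\begin{proof}
We may take $s=1$. Near each point of $\cB_{1/2}(p)$ the surface is the graph of a function $u$ over a disk of fixed radius in the tangent plane, with $\|u\|_{C^2}\leq C\mu$. By \cite[Lemma 2.8]{BGLZ}, $u$ solves a uniformly elliptic equation $F(Du,D^2u)=0$ with $F(0,0)=0$. By \cite[Lemma 2.5]{BGLZ}, $\|u\|_{C^{2,\alpha}}\leq C\|u\|_{L^\infty}$ on the disk of half the radius.
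\end{proof}

In isothermal coordinates, the Gauss equation and Schauder theory show that the metric and the immersion are both $C^{2,\alpha}$. So geodesics and Jacobi fields behave as usual. Moreover, a relatively compact intrinsic ball in a simply connected solution is a disk, because the Gauss--Bonnet formula excludes geodesic loops and bigons.

We say that an immersion $X:M\to\R^3$ is a \emph{limit} of embedded surfaces $\Sigma_n$ if, for each compact domain $Q\subset M$ and all large $n$, there are orientation preserving embeddings $Q\to\Sigma_n$ that converge to $X|_Q$ in $C^2$.

\begin{lemma}\label{blow}
Let $\Omega_n$ be simply connected embedded solutions. Suppose that $\cB_{r_n}(p_n)$ is relatively compact in $\Omega_n$ and that $r_n|\sigma(p_n)|\to\infty$. Then there are $q_n\in\cB_{r_n/2}(p_n)$ such that, with $\lambda_n=|\sigma(q_n)|$, we have $\lambda_nr_n\to\infty$, and a subsequence of $\lambda_n(\Omega_n-q_n)$ has a limit that is a complete, simply connected, nonplanar solution with $|\sigma|\leq2$.
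\end{lemma}

\begin{proof}
Let $q_n$ maximize $|\sigma(q)|\,(r_n/2-d(q,p_n))$, and put $2\rho_n=r_n/2-d(q_n,p_n)$. Then $\lambda_n\rho_n\to\infty$, and $|\sigma|\leq2\lambda_n$ on $\cB_{\rho_n}(q_n)$. Lemma \ref{holder} gives a complete limit with $|\sigma|=1$ at the base point. It is simply connected because all the balls $\cB_\rho(q_n)$, $\rho\leq\rho_n$, are disks.
\end{proof}

The next lemma is in the spirit of \cite{SS}. We use the following theorem of White \cite{Wh} (see also \cite{MS}). A complete, simply connected immersed surface with $K\leq0$ and $\int|\sigma|^2<\infty$ has a limit normal at infinity. Outside a compact set it is an $m$-sheeted graph over the exterior of a disk, and $\int K=2\pi(1-m)$.

\begin{lemma}\label{btc}
\emph{(i)} A complete, simply connected solution of finite total curvature that is a limit of embedded surfaces is a plane.

\emph{(ii)} Let $\Omega$ be a simply connected, relatively compact domain in a limit of embedded solutions, with $\int_\Omega|K|\leq b$. If $\cB_r(p)$ is relatively compact in $\Omega$, then $|\sigma(p)|\leq C/r$, where $C$ depends only on $\Lambda$ and $b$.
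\end{lemma}

\begin{proof}
(i) For large $R$ the surface contains a curve $(Re^{i\theta},u(\theta))$, $\theta\in\R/2\pi m\mathbb{Z}$, which is simple in the abstract surface and along which the tangent plane is not vertical. So the approximating surfaces contain simple closed curves $(Re^{i\theta},u_n(\theta))$ with the same period. The function $u_n(\theta+2\pi)-u_n(\theta)$ has mean zero, so it vanishes somewhere. This forces $m=1$, and hence $K\equiv0$.

(ii) By approximation we may assume that $\Omega$ is embedded. If the estimate failed, Lemma \ref{blow} would give a nonplanar limit of finite total curvature, contradicting (i).
\end{proof}

By \emph{polar coordinates} on a surface with $K\leq0$ we mean a $C^1$ diffeomorphism $\Psi$ from $(0,\infty)\times\mathbb{S}^1$ onto an open subset, given by the normal geodesics issuing from a point or from a closed convex curve. The metric then reads $dt^2+J^2d\vartheta^2$, where
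\begin{equation}\label{jacobi}
J_{tt}=-KJ\geq0,\qquad J\geq 0,\qquad J_t\geq0 .
\end{equation}

\begin{lemma}\label{polar}
Let $E$ be an annular end of a complete solution $\Sigma$, and suppose that $E$ has infinite total curvature. Then the injectivity radius of $\Sigma$ tends to infinity along $E$, and there are polar coordinates whose image contains a subend of $E$ and has compact closure outside $E$.
\end{lemma}

\begin{proof}
This is clear if $\Sigma$ is simply connected. Otherwise $\partial E$ represents an element $g$ of infinite order in $\pi_1(\Sigma)$.

Suppose that the injectivity radius stays bounded along a divergent sequence in $E$. The shortest geodesic loops at these points are simple, lie in $E$, are homotopic to $\partial E$ and diverge. Each has a single corner. By the Gauss--Bonnet formula, the total curvature between $\partial E$ and these loops is bounded, a contradiction.

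Now regard $E$ as an end of the covering of $\Sigma$ associated with $\langle g\rangle$. The displacement function $\ell$ of $g$ is a convex $C^2$ function on this covering, and $\ell\to\infty$ along $E$. For $c>\max_{\partial E}\ell$, the set $\{\ell\leq c\}$ is totally convex, and $\{\ell=c\}\cap E$ is a compact $C^2$ curve. Its outward normal geodesics have no focal points, are pairwise disjoint, and fill $E\cap\{\ell>c\}$. The curve is connected because $E$ has only one end.
\end{proof}

\section{The gap above a sheet}\label{S3}

Throughout this section and the next, we fix $\eps\in(0,1)$.

\begin{definition}
A solution $M$ of \eqref{h} is \emph{admissible} if
\begin{equation}\label{strict}
h(t)\geq\eps t\qquad\text{for } 0\leq t\leq\eps,
\end{equation}
and $M$ is a limit of surfaces $\Sigma_n$ with the following properties. Each $\Sigma_n$ solves \eqref{h} for a function $h_n$, and $h_n\to h$ locally uniformly. Each $\Sigma_n$ is properly embedded in a set $U_n$, which is an open ball or $\R^3$. Every compact subset of $\R^3$ lies in $U_n$ for large $n$.
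\end{definition}

The surface $\Sigma_n$ divides $U_n$ into two components. We denote by $W_n$ the one to which $N$ points.

Identify the horizontal plane with $\mathbb{C}$, and let $D_L=\{|\zeta|<L\}$. Let $\Phi(\zeta)$ be either $s\zeta$ or $se^{\zeta}$, with $s>0$. A \emph{sheet} of radius $L$ is a function $u$, defined near $\overline{D}_L$, such that $\zeta\mapsto(\Phi(\zeta),u(\zeta))$ parametrizes injectively a domain of the abstract surface $M$ on which $N$ points upward. The symbols $Du$, $D^2u$, $\Delta u$ and $dx$ always refer to the horizontal variable $x=\Phi(\zeta)$. The sheet is \emph{$\delta$-flat} if
\[
|Du|\leq\delta,\qquad \|D^2u\|_{C^\alpha(\overline{D}_L)}\leq\delta\min\{1,1/s\},
\]
where the H\"older norm is taken with respect to $\zeta$. For large $n$, a sheet of $M$ determines sheets $u_n$ of $\Sigma_n$, with the same $\Phi$, and $u_n\to u$ in $C^2$.

\begin{lemma}\label{gap}
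Let $a\geq1$ and $L\geq4a$. There is $\delta>0$, depending only on $\Lambda,\eps,L$, with the following property. Let $u$ be a $\delta$-flat sheet of radius $L$ in an admissible surface, and let
\[
0<G<\frac{\eps}{4\pi}\,\log\frac{L}{3a}\ \int_{D_a}|D^2u|\,dx .
\]
Then, for large $n$, the segments $\{\Phi(\zeta)\}\times(u_n(\zeta),u_n(\zeta)+G)$ with $|\zeta|\leq a$ do not meet $\Sigma_n$.
\end{lemma}

\begin{proof}
We use the operator norm for $D^2u$. The upward principal curvatures of a graph $\varphi$ with $|D\varphi|\leq 1$ differ from the eigenvalues of $D^2\varphi$ by at most $C|D\varphi|^2|D^2\varphi|$. On our sheet, \eqref{strict} gives $H\geq\eps\tau$, and so $2H\geq\eps\kappa_1\geq\eps|\kappa_2|$. For small $\delta$ it follows that
\begin{equation}\label{sub}
\Delta u\geq\tfrac{\eps}{2}\,|D^2u| .
\end{equation}
In the same way, if $|D\varphi|$ is small in terms of $\eps$, the upward curvatures of $\varphi$ satisfy
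\begin{equation}\label{test}
H_\varphi+\eps\tau_\varphi\geq\tfrac14\Delta\varphi\qquad\text{wherever }\Delta\varphi\geq0 .
\end{equation}

Let $\psi$ be the harmonic function on $D_L$ that equals $u$ on $\partial D_L$. Since $\Phi$ is conformal, $\psi$ is also harmonic in $x$. The Green function of $D_L$ is at least $\frac1{2\pi}\log\frac{L}{3a}$ on $\overline{D}_a\times\overline{D}_a$. So \eqref{sub} yields
\begin{equation}\label{green}
\psi-u\geq\frac{\eps}{4\pi}\,\log\frac{L}{3a}\ \int_{D_a}|D^2u|\,dx\qquad\text{on }\overline{D}_a .
\end{equation}
The Schauder estimates for $\psi-u$ give $|D\psi|+|D^2\psi|\leq C\delta$ on $\overline{D}_L$. Put
\[
\varphi=\psi+\eta\,(|\zeta|^2-L^2-1).
\]
For small $\delta$ and $\eta>0$, we have $\Delta\varphi>0$ and $\tau_\varphi\leq\eps$ on $\overline{D}_L$, and \eqref{test} applies.

Fix a constant $T_0>\max\psi$. Let $v_n(\zeta)$ be the smallest $t>u_n(\zeta)$ such that $(\Phi(\zeta),t)\in\Sigma_n$ or $t=T_0+1$. Since $\Sigma_n$ is properly embedded, $v_n$ is lower semicontinuous and $v_n>u_n$. The region $u_n<t<v_n$ lies in $W_n$.

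We claim that $\varphi\leq v_n$ for large $n$. On $\partial D_L$ we have $\varphi=u-\eta<u_n$. So if the claim fails, $\varphi-v_n$ has a positive maximum at an interior point $\zeta_0$. A vertical translate of the graph of $\varphi$ then passes through the point $(\Phi(\zeta_0),v_n(\zeta_0))\in\Sigma_n$. Near this point, the region below that graph lies in $W_n$. Therefore $\Sigma_n$ touches the graph from above, and its normal there points \emph{downward}. By the monotonicity of the equation,
\[
0\leq-H_\varphi-h_n(\tau_\varphi)\leq-H_\varphi-\eps\tau_\varphi+o(1)\qquad\text{at }\zeta_0 .
\]
For large $n$ this contradicts \eqref{test}, and the claim follows. Taking $\eta$ small and using \eqref{green} completes the proof.
\end{proof}

The first consequence is that there are no long multivalued graphs.

\begin{lemma}\label{spiral}
There are $L$ and $\delta>0$, depending only on $\Lambda$ and $\eps$, such that an admissible surface that contains a $\delta$-flat sheet of radius $L$ with $\Phi(\zeta)=se^\zeta$ is planar.
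\end{lemma}

\begin{proof}
Let $I=\int_{D_8}|D^2u|\,dx$ and $w(\zeta)=u(\zeta+2\pi i)-u(\zeta)$ for $\zeta\in D_1$. The number $I$ does not change if $x$ is dilated. Applying the Poincar\'e inequality twice on $D_8$, we find an affine function $A$ of $x$ with $\int_{D_8}|u-A\circ\Phi|\,d^2\zeta\leq CI$. Since $A\circ\Phi$ has period $2\pi i$,
\[
\int_{D_1}|w|\,d^2\zeta\leq C_0I
\]
for an absolute constant $C_0$.

On the other hand, $\zeta$ and $\zeta+2\pi i$ give two distinct points of $\Sigma_n$ on the same vertical line. Apply Lemma \ref{gap}, with $a=8$, to the lower one. Letting $n\to\infty$, we obtain
\[
|w|\geq\frac{\eps}{4\pi}\log\frac{L}{24}\cdot I\qquad\text{on } D_1 .
\]
Choose $L\geq32$ with $\eps\log(L/24)>4C_0$. Then $I=0$, so the surface contains a planar open set and is planar.
\end{proof}

The second consequence is that curvature takes up volume.

\begin{lemma}\label{pack}
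There are $\delta_1\in(0,1)$ and $C$, depending only on $\Lambda$ and $\eps$, with the following property. Let $M$ be admissible, let $0<s\leq R$, and let $p_1,\dots,p_j$ be points of $M$ that lie in $B_R(0)$. Suppose that the balls $\cB_s(p_i)$ are relatively compact and pairwise disjoint, and that $|\sigma|\leq\delta_1\min\{1,1/s\}$ on them. Then
\[
s^2\sum_{i}\int_{\cB_{s/16}(p_i)}|\sigma|\leq CR^3 .
\]
\end{lemma}

\begin{proof}
Let $\delta$ be given by Lemma \ref{gap} for $a=1$ and $L=4$. Split the points into a bounded number of families, in each of which the normals $N(p_i)$ are within $\delta/4$ of a fixed vector. It suffices to treat one family, and we take that vector to be vertical.

If $\delta_1$ is small, Lemma \ref{holder} shows that $\cB_{s/2}(p_i)$ contains a $\delta$-flat sheet of radius $4$. It is centered at $p_i$, with $\Phi(\zeta)=s\zeta/16$ up to a translation. Its part over $D_1$ contains $\cB_{s/16}(p_i)$. By Lemma \ref{gap}, for large $n$ there is a cylinder of height
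\[
G_i=c\int_{\cB_{s/16}(p_i)}|\sigma|\leq Cs
\]
standing on the corresponding piece of $\Sigma_n$ and free of $\Sigma_n$. Two vertical segments that start at different points of $\Sigma_n$, go upward and avoid $\Sigma_n$ are disjoint. Hence these cylinders are pairwise disjoint. They lie in $B_{CR}(0)$ and have volumes $\pi(s/16)^2G_i$.
\end{proof}

\begin{lemma}\label{cubic}
There is $d_0$, depending only on $\Lambda$ and $\eps$, with the following property. Let $M$ be admissible with $|\sigma|\leq A$. Let $Q\subset M$ have a relatively compact $d_0$-neighborhood and lie in $B_R(0)$, with $R\geq1$. Then $\int_Q|K|\leq CR^3$, where $C$ depends only on $\Lambda$, $\eps$ and $A$.
\end{lemma}

\begin{proof}
Put $\mu=\delta_1/2$. There is $d=d(\Lambda,\eps)$ such that every relatively compact ball of radius $d$ contains a point with $|\sigma|\leq\mu$. Indeed, if $|\sigma|>\mu$ on the ball, then $N$ expands lengths there by a factor at least $c\mu$. If $c\mu d>\pi$, all half great circles starting at the normal of the center can be lifted. By continuity the lifts end at the same point. They define a section $\mathbb{S}^2\to M$ of the local diffeomorphism $N$, so $M$ is compact. This is incompatible with $K\leq0$.

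Set $d_0=2d+3$. By Lemma \ref{holder} we can choose $s\in(0,1)$, depending on $\Lambda,\eps,A$, so that $|\sigma|$ oscillates by at most $\mu/2$ on the balls of radius $s$ considered below. Let $\{p_i\}$ be a maximal $s/16$-separated set among the points within distance $d$ of $Q$ at which $|\sigma|\leq\mu$. Since the curvature is bounded, the balls $\cB_s(p_i)$ can be split into a bounded number of disjoint families. Lemma \ref{pack} gives
\[
\sum_i\int_{\cB_{s/16}(p_i)}|\sigma|\leq CR^3 .
\]
This bounds the integral of $|\sigma|$ over $Q\cap\{|\sigma|\leq\mu\}$.

A point of $Q$ with $|\sigma|>\mu$ is within distance $d$ of a point with $|\sigma|=\mu$. So it is within distance $d+1$ of some $p_i$ such that $|\sigma|\geq\mu/2$ on $\cB_{s/16}(p_i)$. There are at most $CR^3$ such $p_i$, and balls of radius $d+1$ have bounded area. Thus $Q\cap\{|\sigma|>\mu\}$ has area at most $CR^3$. As $|K|\leq A|\sigma|\leq A^2$, the lemma follows.
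\end{proof}

\section{The total curvature of an admissible surface}\label{S4}

\begin{proposition}\label{key}
Let $M$ be admissible with bounded $|\sigma|$, and let $\Psi$ be polar coordinates on $M$. Then the image of $\Psi$ has finite total curvature.
\end{proposition}

\begin{proof}
Let $\Theta(t)=\int J_t(t,\vartheta)\,d\vartheta$. By \eqref{jacobi}, $\Theta(t)-\Theta(0)$ is the total curvature of the image of $(0,t)\times\mathbb{S}^1$. Suppose that $\Theta(t)\to\infty$. We will find a sheet as in Lemma \ref{spiral}, which is a contradiction because $M$ is not planar.

Let $L$ be the constant of that lemma. Put $m=L+4$, and fix $T$ such that
\begin{equation}\label{T}
\log\frac{T-3}{100m}\geq2L+4 .
\end{equation}

\smallskip
\emph{Step 1: many sectors of bounded total curvature.}
The curve $\Psi(t,\cdot)$ lies in a Euclidean ball of radius $t+C$ about the origin. So Lemma \ref{cubic} gives $\Theta(t)\leq Ct^3$ for $t\geq1$. Hence there are arbitrarily large $r$ with
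\[
\Theta(Tr)\leq T^4\,\Theta(r).
\]
For such an $r$, choose at least $\Theta(r)/4m$ disjoint open arcs $I\subset\mathbb{S}^1$ with $\int_IJ_t(r,\cdot)=2m$. Fewer than $\Theta(r)/8m$ of them satisfy $\int_IJ_t(Tr,\cdot)>8mT^4$, and we discard those. The remaining arcs, at least $\Theta(r)/8m$ in number, define disjoint simply connected sectors
\[
\Omega_I=\Psi\big((r,Tr)\times I\big),\qquad \int_{\Omega_I}|K|\leq8mT^4 .
\]

Let $\beta$ be the primitive of $J_t(r,\cdot)$ on $I$ that runs from $-m$ to $m$. Put
\[
I'=\{|\beta|\leq m-1\},\qquad \Omega_I'=\Psi\big([2r,(T-1)r]\times I'\big).
\]
By \eqref{jacobi}, $J(t,\vartheta)\geq(t-r)J_t(r,\vartheta)$. Along a curve of length less than $r/2$ that starts in $\Omega'_I$, we thus have $t>3r/2$, and $\beta$ changes by less than $1$. So $\Omega_I'$ is at distance at least $r/2$ from $\partial\Omega_I$. By Lemma \ref{btc}(ii),
\begin{equation}\label{C1r}
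|\sigma|\leq C_1/r\qquad\text{within distance } r/4\text{ of }\Omega'_I,
\end{equation}
where $C_1$ does not depend on $r$ or $I$.

\smallskip
\emph{Step 2: one of the sectors is almost flat.}
Fix $\eta>0$. Suppose that $\Omega_I'$ contains a point $p_I$ with $|\sigma(p_I)|\geq\eta/r$. By \eqref{C1r} and Lemma \ref{holder}, there is a small $c>0$, independent of $r$ and $I$, such that for $s=cr$ we have $\cB_s(p_I)\subset\Omega_I$ and
\[
|\sigma|\leq\delta_1/s\ \text{ on }\cB_s(p_I),\qquad |\sigma|\geq\eta/2r\ \text{ on }\cB_{s/16}(p_I).
\]
When $r$ is large, $s\geq1$. Each such sector then contributes at least a fixed multiple of $r^3$ to the left side of the inequality in Lemma \ref{pack}, applied with $R=2Tr$. So the number of these sectors is bounded independently of $r$.

Since $\Theta(r)\to\infty$, we can choose a sequence $r\to\infty$, and one arc $I$ for each $r$, such that
\begin{equation}\label{flat}
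r\max_{\Omega'_I}|\sigma|\to0 .
\end{equation}

\smallskip
\emph{Step 3: an almost flat sector contains a multivalued graph.}
Choose an arc $I''\subset I'$ with $\int_{I''}J_t(2r,\cdot)=2m-2$. This is possible because $J_t$ is nondecreasing in $t$. Since $J(2r,\cdot)\leq J(0,\cdot)+2rJ_t(2r,\cdot)$, the curve $\Psi(\{2r\}\times I'')$ has length at most $4mr$ for large $r$. Move one of its points to the origin, with $N=e_3$ there. By \eqref{flat}, $N\to e_3$ uniformly on $\Psi([2r,(T-1)r]\times I'')$.

Let $\Pi$ be the horizontal projection. Put $\nu(\vartheta)=\Psi_t(2r,\vartheta)$, and let $\omega(\vartheta)$ be a continuous argument of $\Pi\nu(\vartheta)$. The tangential part of $\nu'$ is $J_t\Psi_\vartheta/J$, and its normal part has length at most $|\sigma|J$. Hence, after orienting $I''$ suitably, $\omega$ increases along $I''$ by a total of $2m-2+o(1)$. Also $|\Psi_{tt}|\leq|\sigma|$, so that for large $r$
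\[
\big|\Pi\Psi(t,\vartheta)-(t-2r)e^{i\omega(\vartheta)}\big|\leq(4m+1)r .
\]

Consider the rectangle $P=[(100m+2)r,(T-1)r]\times I''$. On $P$ the map $\Pi\Psi$ has a continuous logarithm $\mathcal{L}$, which is a local diffeomorphism and satisfies
\[
\big|\mathcal{L}(t,\vartheta)-\log(t-2r)-i\omega(\vartheta)\big|\leq\tfrac1{10}.
\]
Let $\zeta_0$ have as real part the mean of $\log(t-2r)$ at the two ends of the $t$-interval, and as imaginary part the mean of $\omega$ at the two ends of $I''$. By \eqref{T} and the choice of $m$, the set $\mathcal{L}(\partial P)$ misses the disk $\zeta_0+D_{L+1}$, while $\mathcal{L}(P)$ meets it. A component of the preimage of this disk covers it, and so it is mapped onto it diffeomorphically.

After a rotation about the vertical axis, the inverse map defines a sheet of radius $L$ with $\Phi(\zeta)=se^\zeta$, where $r\leq s\leq Tr$. This sheet is defined on all of $D_{L+1}$. By \eqref{flat} and Lemma \ref{holder}, it is $\delta$-flat for any given $\delta>0$ when $r$ is large. This contradicts Lemma \ref{spiral}.
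\end{proof}

\section{Proof of the main results: the case $f'(0)\neq-1$}\label{S5}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that the estimate fails for a sequence $\Sigma_n,U_n,p_n,r_n$. Apply Lemma \ref{blow} to the balls $\cB_{r_n/2}(p_n)$. We obtain a complete, simply connected, nonplanar solution $M$ of bounded curvature, which is a limit of $\lambda_n(\Sigma_n-q_n)$. The sets $\lambda_n(U_n-q_n)$ contain balls centered at the origin whose radii tend to infinity.

The surface $M$ solves \eqref{h} for $h_\infty(t)=\lim h(\lambda_nt)/\lambda_n$. We may assume that $\lambda_n\to\lambda\in[0,\infty]$.
\begin{itemize}
\item If $\lambda=0$, then $h_\infty(t)=h'(0)t$.
\item If $0<\lambda<\infty$, then $h'_\infty(0)=h'(0)$.
\item If $\lambda=\infty$, then \eqref{infty} gives $|h_\infty(t)|\geq\eps t$ for all $t$ and some $\eps>0$.
\end{itemize}
In each case, reversing the orientations if necessary, $h_\infty$ satisfies \eqref{strict} for some $\eps$. So $M$ is admissible.

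Proposition \ref{key}, applied to polar coordinates centered at a point, shows that $M$ has finite total curvature. By Lemma \ref{btc}(i), $M$ is a plane. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Orient $\Sigma$ so that $h'(0)>0$. Then every domain of $\Sigma$ is admissible, with $\Sigma_n=\Sigma$ and $U_n=\R^3$.

Suppose that $E$ has infinite total curvature. By Lemma \ref{polar}, the injectivity radius tends to infinity along $E$. If \eqref{infty} holds, Theorem \ref{T1} then shows that $|\sigma|$ is bounded on $E$. So in both cases $|\sigma|$ is bounded on a neighborhood of the closure of the image of the polar coordinates of Lemma \ref{polar}. Proposition \ref{key} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
(i) By Theorem \ref{T2}, $\Sigma$ has finite total curvature. By \cite[Lemma 2.1 and Theorem 1.2]{BGLZ}, each end is the graph of a function $u$ over the exterior of a disk, with $Du\to0$, and $u$ has a limit in $[-\infty,+\infty]$. If the limit is infinite, we may assume that it is $+\infty$. With the upward normal, the graph solves \eqref{W} either for $f$ or for $-f^{-1}(-t)$, whose derivative at $0$ is $1/f'(0)$. Then \cite[Theorem 1.3]{BGLZ} gives the growth rate $|x|^{1-a}$.

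(ii) The height function has a limit at the only end, so it attains a maximum or a minimum on $\Sigma$. By the strong maximum principle, $\Sigma$ is a plane.

(iii) We use Alexandrov reflection, as in \cite{Sch,EM}, with a barrier in place of a precise expansion at infinity. The two ends are disjoint, so their limit planes are parallel, and we take them horizontal. For some $R$, the part of $\Sigma$ over $\{|x|\leq R\}$ is compact, and the rest consists of two graphs $u_-<u_+$. Let $W$ be the component of $\R^3\setminus\Sigma$ that contains the regions above $u_+$ and below $u_-$, and orient $\Sigma$ toward $W$.

Both $u=u_+$ and $u=-u_-$ solve the equation $F(Du,D^2u)=0$, where $F=H-h(\tau)$. For bounded gradients, $F$ is uniformly elliptic and $|F(p,A)-F(q,A)|\leq C|A||p-q|$. By \cite[Lemma 2.15]{BGLZ}, $|D^2u|\leq C|x|^{-1-\gamma}$ for some $\gamma>0$.

Given $t\in\R$, let $*$ denote reflection in the plane $\{x_1=t\}$, and put $y=t-x_1$ and $u^*(x)=u(x^*)$. We work in $\{y\geq0\}$, where $|D^2u^*|\leq C(1+y)^{-1-\gamma}$. Define $g(y)$ by
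\[
g(0)=0,\qquad g'(y)=\exp\big(C'(1+y)^{-\gamma}\big).
\]
If $C'$ is large, then $F<0$ on $u^*+\eta g$ for all small $\eta>0$. Since $Du\to0$, we have $|u^*-u|=o(1)\,y$ as $|x|\to\infty$. Thus $u\leq u^*+\eta g$ outside a compact set. Call $t$ \emph{good} if $(W\cap\{x_1>t\})^*\subset W$. The barrier gives two facts.

(a) \emph{Every $t>R$ is good.} Here $u_+^*$ is defined on all of $\{y\geq0\}$. Suppose that some point of $\Sigma$ lies strictly above its graph. Then for small $\eta$, the function $x_3-u_+^*-\eta g$ has a positive interior maximum on $\Sigma\cap\{y\geq0\}$. A translate of the graph of $u_+^*+\eta g$ touches $\Sigma$ there from above. The region above that graph lies in $W$, so $N$ points upward at the contact point. This contradicts $F<0$. The lower end is treated in the same way.

(b) \emph{Let $|t|\leq R+1$ and $\rho=4R+4$. If the inclusion that defines goodness holds over $\{|x|\leq\rho\}$, then $t$ is good.} Indeed, $u-u^*-\eta g$ cannot have a positive maximum in $\{y\geq0,\ |x|\geq\rho\}$, and we let $\eta\to0$.

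Now decrease $t$ from $+\infty$. Suppose first that some $t<-R$ is good. Then (a), applied from the other side, gives the opposite inclusion, so $\{x_1=t\}$ is a plane of symmetry.

Otherwise, let $t_0\in[-R,R]$ be the smallest number such that every $t\geq t_0$ is good. At $t_0$, either the reflected surface touches $\Sigma$ in $\{x_1<t_0\}$, or $\Sigma$ is orthogonal to $\{x_1=t_0\}$ at some point. If neither happened, the inclusion over $\{|x|\leq\rho\}$ would persist for $t$ slightly smaller than $t_0$, by compactness, and (b) would contradict the choice of $t_0$. The strong maximum principle or the Hopf lemma now shows that $\{x_1=t_0\}$ is a plane of symmetry.

So $\Sigma$ has a vertical plane of symmetry in every direction. Each of these reflections preserves the projection of $\{N_3=0\}$, which is a nonempty compact set. All the planes therefore pass through the circumcenter of that set, and $\Sigma$ is rotational.
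\end{proof}

\section{Proof of the main results: the case $f'(0)=-1$}\label{S6}

\begin{proof}[Proof of Theorem \ref{T3}]
Now $h\in C^{1,1}_{loc}$ and $h'(0)=0$. Up to a dilation, it suffices to solve $H=h_\lambda(\tau)$, where $h_\lambda(t)=h(\lambda t)/\lambda$ and $\lambda>0$ is small. For $0\leq t\leq2$,
\begin{equation}\label{small}
|h_\lambda(t)|\leq C\lambda t^2,\qquad|h_\lambda'(t)|\leq C\lambda t .
\end{equation}

We look for a helicoidal surface $X(s,\theta)=(e^{i\theta}\gamma(s),\theta)$, where $\gamma$ is a unit speed curve in $\mathbb{C}$ with curvature $\kappa$. Following Perdomo \cite{Pe}, write $\gamma=(\xi+i\eta)\gamma'$, so that
\begin{equation}\label{sled}
\xi'=1+\kappa\eta,\qquad\eta'=-\kappa\xi .
\end{equation}
Put $w=\sqrt{1+\xi^2}$, $y=\eta/w$, $b=1+\kappa\eta$ and $q=w^2H$. The normal is $(ie^{i\theta}\gamma',-\xi)/w$. In the orthonormal frame $X_s$, $(X_\theta+\eta X_s)/w$, the shape operator is
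\[
S=\frac1{w^2}\begin{pmatrix}\kappa w&b\\ b&yb\end{pmatrix}.
\]
Hence $2q=\kappa w+yb$, and we find
\begin{equation}\label{form}
\kappa=\frac{2q-y}{w(1+y^2)},\qquad b=\frac{1+2qy}{1+y^2},\qquad K=-\frac{b}{w^4},\qquad\tau=\frac{\sqrt{q^2+b}}{w^2}.
\end{equation}
The equation $H=h_\lambda(\tau)$ becomes
\begin{equation}\label{q}
q=w^2h_\lambda\big(w^{-2}\sqrt{q^2+b}\,\big).
\end{equation}

For $|q|,|y|\leq1/4$ we have $3/4\leq b\leq9/8$. By \eqref{small}, for small $\lambda$ the right side of \eqref{q} is a contraction in $q\in[-1/4,1/4]$. So \eqref{q} defines a locally Lipschitz function $q(\xi,y)$, even in $\xi$, with $|q|\leq C\lambda/w^2$. Taking $\xi$ as the parameter, \eqref{sled} reduces to
\begin{equation}\label{ode}
\frac{dy}{d\xi}=-\frac{2q\,\xi}{b\,w^2}.
\end{equation}
Conversely, a solution of \eqref{ode} gives a solution of \eqref{sled}, with $ds=d\xi/b$ and with $\kappa$ defined by \eqref{form}. It therefore gives a curve $\gamma$ for which $X$ solves the equation.

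The right side of \eqref{ode} is at most $C\lambda|\xi|/w^4$ in absolute value. So for $|y_0|\leq1/8$ and small $\lambda$, the solution with $y(0)=y_0$ is defined on $\R$ and is even. It has a limit $y_\infty$ at infinity, which depends continuously on $y_0$ and satisfies $|y_\infty-y_0|\leq C\lambda$. By the intermediate value theorem, we can choose $y_0$ so that $y_\infty=0$.

Then $|y|\leq C\lambda/w^2$, and \eqref{form} gives $|\kappa|\leq C\lambda/w^3$. Thus $\int|\kappa|\,ds<1$ for small $\lambda$, and $\gamma$ is an entire graph over a line. The horizontal sections of $X$ are rotated copies of $\gamma$, so $X$ is a proper embedding of $\R^2$. By \eqref{form}, its curvature is bounded and $K<0$. Since the surface is invariant under screw motions, its total curvature is infinite.
\end{proof}

\end{document}
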